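\documentclass[10pt]{article}
\usepackage[plain]{fullpage}
\usepackage{times,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newenvironment{proofclaim}{\par\noindent{\it Proof of claim}. }{\hfill$\lozenge$\par\medskip}

\newcommand{\dic}{\vec{\chi}}
\newcommand{\bid}{\overleftrightarrow}
\newcommand{\bic}{\omega_{\leftrightarrow}}
\newcommand{\jn}{\omega_{\Rightarrow}}
\newcommand{\dmin}{\Delta_{\min}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Reed's bound for digraphs with bounded $\Delta_{\min}$,\\ up to a small additive error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a digraph in which each vertex has in-degree or out-degree at most $\Delta$. Picasarri-Arrieta showed that if $\Delta\geq 3$ and $D$ has dichromatic number $\Delta+1$, then $D$ contains a directed join of two bidirected complete graphs with $\Delta+1$ vertices in total. We extend this to dichromatic numbers far below $\Delta$. If all such joins in $D$ have at most $\omega\leq\Delta+1$ vertices, we prove that
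\[
\dic(D)\leq \frac{\Delta+1+\omega}{2}+O\Big(\log(\Delta+2-\omega)+\frac{\Delta+1}{\omega}\Big).
\]
The main term is the bound conjectured by Reed for graphs, and it is best possible. The error is $O(\log\Delta)$ when $\omega\geq \Delta/\log\Delta$, and it can be replaced by $O(\sqrt{\Delta+1-\omega})$ for all $\omega$. The same bounds hold in terms of the maximum out-degree and the biclique number.
\end{abstract}

\section{Introduction}

\subsection{Graph colouring}

Brooks' Theorem~\cite{brooks} says that a graph of maximum degree $\Delta\geq3$ needs $\Delta+1$ colours only if it contains $K_{\Delta+1}$. The next case is the Borodin--Kostochka conjecture, a proof of which has recently been given in~\cite{bk}. Reed proposed the following general relation between the chromatic number $\chi$, the maximum degree $\Delta$ and the clique number $\omega$.

\begin{conjecture}[Reed~\cite{reed}]\label{conj:reed}
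Every graph $G$ satisfies $\chi(G)\leq\lceil\frac12(\Delta(G)+1+\omega(G))\rceil$.
\end{conjecture}

Reed proved that $\chi\leq\lceil(1-\varepsilon)(\Delta+1)+\varepsilon\omega\rceil$ for some $\varepsilon>0$. Hurley, de Joannis de Verclos and Kang~\cite{hjk} obtained $\varepsilon=0.119$ for large $\Delta$; see also~\cite{palette} for a recent local inequality of Reed type. The fractional relaxation of the conjecture is true~\cite{mr}.

Equality holds in Conjecture~\ref{conj:reed} for a $5$-cycle whose vertices are blown up into cliques of the same size. Another example, essentially from~\cite{reed}, covers a wider range. Let $2\leq j\leq\Delta/2$. By a theorem of Kim~\cite{kim}, some triangle-free graph on $2j$ vertices has independence number $O(\sqrt{j\log j})$. Adding $\Delta+1-2j$ isolated vertices and taking the complement gives a graph $G$ of maximum degree $\Delta$ with
\begin{equation}\label{eq:example}
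\chi(G)\geq\Delta+1-j\qquad\text{and}\qquad\omega(G)\leq\Delta+1-2j+O(\sqrt{j\log j}).
\end{equation}

\subsection{Digraph dicolouring}

Our digraphs are finite and have no loops or parallel arcs. A set of vertices is \emph{acyclic} if it contains no directed cycle. A \emph{$k$-dicolouring} of $D$ is a colouring of $V(D)$ with $k$ colours whose classes are acyclic. The least possible $k$ is the \emph{dichromatic number} $\dic(D)$, introduced by Neumann-Lara~\cite{nl}. We write $\Delta^+(D)$ for the maximum out-degree, and we set $\dmin(D)=\max_v\min\{d^+(v),d^-(v)\}$.

A \emph{digon} is a directed cycle of length $2$, and an \emph{oriented graph} is a digraph without one. Replacing the edges of a graph $G$ by digons gives the digraph $\bid G$. A \emph{biclique} is a set of vertices pairwise joined by digons, and $\bic(D)$ is the largest size of a biclique. The \emph{directed join} $\bid{K_r}\Rightarrow\bid{K_s}$ consists of two disjoint bicliques of sizes $r,s\geq0$ and all arcs from the first to the second. We let $\jn(D)$ be the largest $r+s$ such that $D$ contains $\bid{K_r}\Rightarrow\bid{K_s}$ as a subdigraph. Thus $\bic\leq\jn\leq2\bic$. On $\bid G$, the parameters $\dic$, $\dmin$ and $\jn$ equal $\chi(G)$, $\Delta(G)$ and $\omega(G)$.

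Greedy colouring gives $\dic(D)\leq\dmin(D)+1$. Our starting point is the following strengthening of the directed version of Brooks' Theorem.

\begin{theorem}[Picasarri-Arrieta~\cite{pa}]\label{thm:pa}
If $\dmin(D)=\Delta\geq3$ and $\jn(D)\leq\Delta$, then $\dic(D)\leq\Delta$.
\end{theorem}

Harutyunyan, Kawarabayashi, Picasarri-Arrieta and Puig i Surroca~\cite{hkpp} saved a second colour: for large $\Delta$, if $\dmin(D)\leq\Delta$ and $\bic(D)<\frac12(\Delta-1)$, then $\dic(D)\leq\Delta-1$. Kawarabayashi and Picasarri-Arrieta~\cite{kp} extended Reed's theorem, with a very small $\varepsilon$, to the larger degree parameter $\max_v\sqrt{d^+(v)d^-(v)}$, and they conjectured analogues for $\dmin$. A bound on $\dmin$ or $\Delta^+$ does not bound the total degree, so the usual arguments based on the Local Lemma do not apply. Even the inequality $\dic\leq(1-\varepsilon)\Delta^++O(1)$ for oriented graphs is posed as a problem in~\cite{kp,hkpp}.

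We show that Reed's bound, with the optimal coefficient $\frac12$, holds for the two parameters of Theorem~\ref{thm:pa} up to a small additive error. We have not optimised the constants.

\begin{theorem}\label{thm:main}
Let $1\leq\omega\leq\Delta+1$ be integers. Let $D$ be a digraph such that
\begin{itemize}
\item[(a)] $\dmin(D)\leq\Delta$ and $\jn(D)\leq\omega$, or
\item[(b)] $\Delta^+(D)\leq\Delta$ and $\bic(D)\leq\omega$.
\end{itemize}
Then
\[
\dic(D)\leq\frac{\Delta+1+\omega}{2}+6\log_2(\Delta+2-\omega)+1500\,\frac{\Delta+1}{\omega}.
\]
\end{theorem}

When $\omega$ is small it pays to increase it, which leads to a uniform bound.

\begin{corollary}\label{cor:sqrt}
Under the hypotheses of Theorem~\ref{thm:main}, $\dic(D)\leq\frac12(\Delta+1+\omega)+1600\sqrt{\Delta+1-\omega}$. In particular, $\dic(D)\leq\lceil(1-\varepsilon)(\Delta+1)+\varepsilon\omega\rceil$ for an absolute constant $\varepsilon>0$.
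\end{corollary}

Hence every oriented graph satisfies $\dic\leq\frac12\dmin+O(\sqrt{\dmin}+1)$, which solves the problem quoted above. Taking $D=\bid G$ gives Conjecture~\ref{conj:reed} up to the same error terms.

Theorem~\ref{thm:pa} finds a large directed join when $\dic=\dmin+1$. In that form, our result reads as follows.

\begin{corollary}\label{cor:join}
Let $D$ be a non-empty digraph with $\dmin(D)=\Delta$ and $\dic(D)\geq\Delta+1-j$, where $j\geq0$. Then $D$ contains $\bid{K_r}\Rightarrow\bid{K_s}$ with
\[
r+s\geq\Delta+1-2j-O(\sqrt{j+1}).
\]
If $j\leq(\frac12-\delta)\Delta$ for a fixed $\delta>0$, then one can take $r+s\geq\Delta+1-2j-12\log_2(j+1)-O_\delta(1)$.
\end{corollary}

By~\eqref{eq:example}, the coefficient $2$ of $j$ cannot be lowered. For $j=0$ the corollary loses an additive constant compared with Theorem~\ref{thm:pa}.

The proof starts by colouring as many vertices as possible with about $\frac12(\Delta+\omega)$ colours. In Section~\ref{sec:move} we show that the uncoloured vertices cannot be trapped in a small set. In Section~\ref{sec:spread} we use this to spread them out until a few extra colours suffice for them. Section~\ref{sec:final} contains the final reductions.

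\section{Moving the uncoloured vertices}\label{sec:move}

In this section and the next, $\Delta\geq0$ and $\omega\geq1$ are integers, $D$ is a digraph with $\Delta^+(D)\leq\Delta$ and $\bic(D)\leq\omega$, and
\[
k=\left\lceil\frac{\Delta+\omega}{2}\right\rceil+1 .
\]
A \emph{hole set} is a set $H\subseteq V(D)$ of minimum size such that $D-H$ is $k$-dicolourable. We write $y^+=\max\{y,0\}$ for a real number $y$. The aim of this section is the following lemma.

\begin{lemma}\label{lem:exchange}
Let $H$ be a hole set, and let $B\subseteq H$ and $B\subseteq U\subseteq V(D)$ satisfy $68|U|<\omega|B|$. Then there are $h\in B$ and $u\notin U\cup H$ such that $u$ has an in-neighbour in $U$ and $(H\setminus\{h\})\cup\{u\}$ is a hole set.
\end{lemma}

We use two classical operations. The first passes the lack of a colour from a vertex to a uniquely coloured neighbour, as in recolouring proofs of Brooks' Theorem (see also~\cite{lonely}). The second replaces one vertex of a colour class by two. It underlies Fajtlowicz's bound on the independence number~\cite{faj} and the fractional version of Conjecture~\ref{conj:reed}.

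Fix $H$, $B$ and a $k$-dicolouring $c$ of $D-H$. The \emph{label} of a coloured vertex $x$ is its colour $c(x)$. Each $h\in B$ gets a label $c(h)$ of its own, which is not a colour. The vertices of $H\setminus B$ get no label and stay uncoloured throughout. For a labelled vertex $x$ and a coloured vertex $u$, we write $x\leadsto u$ if $c(x)\neq c(u)$ and $u$ is the only out-neighbour of $x$ coloured $c(u)$.

A \emph{chain} is a sequence $x_0\leadsto x_1\leadsto\dots\leadsto x_\ell$ with $\ell\geq0$, $x_0\in B$ and pairwise distinct labels. To \emph{shift} it, we give $x_{i-1}$ the colour $c(x_i)$ for $1\leq i\leq\ell$ and leave $x_\ell$ uncoloured. Each class met by the chain loses a vertex and gains a sink, and the other classes do not change. So $(H\setminus\{x_0\})\cup\{x_\ell\}$ is a hole set. Two chains with no common label can be shifted simultaneously.

A set $\Lambda$ of labels \emph{reaches} a labelled vertex $x$ if some chain ending at $x$ has all its labels in $\Lambda\cup\{c(x)\}$. Let $\Lambda_p$ contain each label independently with probability $p$, and let $S_p(x)$ be the probability that $\Lambda_p$ reaches $x$. This is a non-decreasing polynomial in $p$ on $[0,1]$, equal to $1$ if $x\in B$. We call $x$ \emph{robust} if $S_{1/2}(x)>\frac{15}{16}$.

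\begin{lemma}\label{lem:robust}
Let $x$ be robust, and let $F$ be a set of at most two colours with $c(x)\notin F$. Then some chain ending at $x$ has no label in $F$. If $y$ is robust and $c(y)\notin F\cup\{c(x)\}$, then there are chains ending at $x$ and at $y$ with no common label and no label in $F$.
\end{lemma}
\begin{proof}
Let $\Lambda=\Lambda_{1/2}$, and let $\Lambda'$ be its complement, which has the same distribution. For a set $F'$ of at most three labels, $\Lambda\setminus F'$ is distributed as $\Lambda$ conditioned on $\Lambda\cap F'=\emptyset$, an event of probability at least $\frac18$. Hence $\Lambda\setminus F'$ fails to reach a given robust vertex with probability less than $\frac12$. This proves the first assertion. It also shows that, for some outcome, $\Lambda\setminus(F\cup\{c(y)\})$ reaches $x$ and $\Lambda'\setminus(F\cup\{c(x)\})$ reaches $y$. The two corresponding chains are as required.
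\end{proof}

For a set $R$ of labelled vertices and a coloured vertex $u$, let $\kappa_R(u)$ be the number of distinct labels of vertices $x\in R$ with $x\leadsto u$. We now show that sets of robust vertices have a large boundary.

\begin{lemma}\label{lem:boundary}
If $R\supseteq B$ is a set of robust vertices, then $\sum_{u\notin R}\kappa_R(u)\geq\frac12\omega|B|-2|R|$, where the sum is over coloured vertices.
\end{lemma}
\begin{proof}
For a coloured vertex $u$, let $P(u)=\{x\in R\mid x\leadsto u\}$. For $x\in R$, let $s(x)$ be the number of vertices $u$ with $x\leadsto u$, and let $n_a(x)$ be the number of out-neighbours of $x$ with label $a$.

\begin{claim}\label{cl:out}
Every $x\in R$ satisfies $s(x)\geq\omega+\sum_{a\neq c(x)}(n_a(x)-2)^+$.
\end{claim}
\begin{proofclaim}
Labels of vertices of $B$ contribute nothing to the sum. For each colour $a\neq c(x)$ we have $n_a(x)\geq1$. Otherwise we could shift a chain that ends at $x$ and avoids $a$, and then colour $x$ with $a$, contradicting the minimality of $|H|$. There are at least $k-1$ such colours, and $s(x)$ of them have $n_a(x)=1$. Therefore
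\[
\Delta\geq 2(k-1)-s(x)+\sum_{a\neq c(x)}(n_a(x)-2)^+ .
\]
The claim follows since $2(k-1)\geq\Delta+\omega$.
\end{proofclaim}

Call a subset of $R$ \emph{multipartite} if any two of its vertices with distinct labels are joined by a digon. Such a set carries at most $\omega$ labels. Let $X(u,a)$ be the set of vertices of $P(u)$ with label $a$. When $|X(u,a)|\geq2$, the label $a$ is a colour different from $c(u)$, and we define
\[
W(u,a)=\{z\in R\mid c(z)\notin\{a,c(u)\},\text{ and every out-neighbour of $z$ coloured $a$ is in }X(u,a)\}.
\]

\begin{claim}\label{cl:multi}
The sets $P(u)$ and $W(u,a)$ are multipartite.
\end{claim}
\begin{proofclaim}
Let $z,z'\in R$ have distinct labels and not be joined by a digon, so that $\{z,z'\}$ is acyclic.

Suppose that $z,z'\in P(u)$. By Lemma~\ref{lem:robust}, we can shift two chains ending at $z$ and $z'$ without changing the class of $u$. We then uncolour $u$ and give its colour to $z$ and $z'$.

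Suppose that $z,z'\in W(u,a)$. We shift two chains ending at $z$ and $z'$ that avoid $a$ and $c(u)$. We then uncolour $u$, give its colour to all of $X(u,a)$, and colour $z$ and $z'$ with $a$.

In both cases, after the shifts we only add to a class an acyclic set that sends no arc to the rest of that class. We thus obtain a dicolouring with $|H|-1$ uncoloured vertices, a contradiction.
\end{proofclaim}

If no label were repeated in any $P(u)$, the lemma would now follow by counting the pairs $x\leadsto u$. We use weights to deal with repeated labels.

When $|X(u,a)|\geq2$, let $W'(u,a)$ be obtained from $W(u,a)$ by deleting the vertices of one most frequent label. Set $w(u,a)=|W'(u,a)|$ and $\mu(u,a)=|W'(u,a)\cap P(u)|$. Each $z\in W'(u,a)$ has at least $w(u,a)$ out-neighbours in $W(u,a)$ with labels different from $c(z)$, and these carry at most $\omega$ labels. By Claim~\ref{cl:out},
\begin{equation}\label{eq:W}
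s(z)\geq\max\{\omega,\ w(u,a)-\omega\}\qquad\text{for all }z\in W'(u,a).
\end{equation}

We write $g(X)=\sum_{x\in X}g(x)$, and call a function $g\colon R\to[0,1]$ \emph{admissible} if
\begin{equation}\label{eq:adm}
g(X(u,a))\leq\max\Big\{1,\ 2-\frac{\mu(u,a)}{\omega}\Big\}\qquad\text{whenever }|X(u,a)|\geq2 .
\end{equation}
For a coloured vertex $u$, let $f_g(u)=\sum_{z\in P(u)}g(z)/s(z)$. If $g$ is admissible, then $g(X(u,a))\leq2$ for all $u$ and $a$. Consequently,
\begin{equation}\label{eq:label}
\text{the vertices with any one label contribute at most $2/\omega$ to $f_g(u)$.}
\end{equation}

\begin{claim}\label{cl:in}
If $g$ is admissible, then $f_g(u)\leq1+4/\omega$ for every coloured vertex $u$.
\end{claim}
\begin{proofclaim}
Let $L$ be the set of labels $a$ with $g(X(u,a))>1$, and let $t=|L|$. For $a\in L$ we have $|X(u,a)|\geq2$ and $g(X(u,a))\leq2-\mu(u,a)/\omega$. Since $P(u)$ carries at most $\omega$ labels,
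\[
g(P(u))\leq\omega+t-\frac1\omega\sum_{a\in L}\mu(u,a).
\]
For $z\in P(u)$, let $e(z)$ be the number of $a\in L$ with $z\in X(u,a)\cup W(u,a)$. For any other $a\in L$, the vertex $z$ has an out-neighbour coloured $a$ outside $X(u,a)$, and it sends arcs to all of $X(u,a)$ by Claim~\ref{cl:multi}. So $n_a(z)\geq3$. Claim~\ref{cl:out} gives $s(z)\geq\omega+t-e(z)\geq\omega$, and hence $(\omega+t)/s(z)\leq1+e(z)/\omega$.

For $a\in L$, the set $P(u)\cap(X(u,a)\cup W(u,a))$ consists of $\mu(u,a)$ vertices of $W'(u,a)$ together with vertices carrying at most two labels. Its weight is therefore at most $\mu(u,a)+4$. It follows that
\[
(\omega+t)f_g(u)\leq g(P(u))+\frac1\omega\sum_{z\in P(u)}g(z)e(z)
\leq g(P(u))+\frac1\omega\sum_{a\in L}(\mu(u,a)+4)\leq\omega+t+\frac{4t}{\omega}.
\]
Dividing by $\omega+t$ proves the claim.
\end{proofclaim}

Define $Tg$ by $Tg(x)=1$ for $x\in B$, and $Tg(x)=(f_g(x)-4/\omega)^+$ for $x\in R\setminus B$.

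\begin{claim}\label{cl:T}
If $g$ is admissible, then so is $Tg$.
\end{claim}
\begin{proofclaim}
By Claim~\ref{cl:in}, $Tg$ takes values in $[0,1]$. Fix $u,a$ with $|X(u,a)|\geq2$, and omit $(u,a)$ from the notation. Let $x\in X$; it is coloured $a$, so it is not in $B$. Every vertex of $P(x)$ lies in $W$ or has label $c(u)$. Thus $P(x)\setminus W'$ carries at most two labels, and~\eqref{eq:label} gives
\[
Tg(x)\leq\sum_{z\in P(x)\cap W'}\frac1{s(z)}.
\]
The sets $P(x)$, $x\in X$, are pairwise disjoint. They are also disjoint from $P(u)$, because a vertex of $P(u)$ whose label is not $a$ has at least $|X|\geq2$ out-neighbours coloured $a$. By~\eqref{eq:W},
\[
Tg(X)\leq\frac{w-\mu}{\max\{\omega,w-\omega\}}
=\frac{(w-\omega)+(\omega-\mu)}{\max\{\omega,w-\omega\}}
\leq1+\frac{(\omega-\mu)^+}{\omega},
\]
which is~\eqref{eq:adm}.
\end{proofclaim}

The map $T$ is monotone and continuous, and the zero function is admissible. Its iterates under $T$ therefore increase to an admissible function $g$ with $Tg=g$. For this function,
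\[
\sum_{u}f_g(u)=g(R)\geq|B|+\sum_{u\in R\setminus B}f_g(u)-\frac{4|R|}{\omega},
\]
where the first sum is over all coloured vertices. So $\sum_{u\notin R}f_g(u)\geq|B|-4|R|/\omega$. By~\eqref{eq:label} we have $f_g(u)\leq2\kappa_R(u)/\omega$, and the lemma follows.
\end{proof}

We apply Lemma~\ref{lem:boundary} to the level sets of $S_p$. This avoids any need to bound the lengths of chains.

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
If some chain leaves $U$, we cut it at its first vertex $u\notin U$ and shift it, which gives the conclusion. Assume that all chains stay in $U$, so that $S_p$ vanishes outside $U$. We show that $\omega|B|\leq68|U|$.

Fix $0<p\leq\frac12$. For a label $a$, let
\[
I_a(x)=\Pr(\Lambda_p\cup\{a\}\text{ reaches }x)-\Pr(\Lambda_p\setminus\{a\}\text{ reaches }x)\geq0 .
\]
Let $\sigma(p)=\sum_xS_p(x)$. Differentiating with respect to each label's probability in turn gives $\sigma'(p)=\sum_{x}\sum_aI_a(x)$; this is the Margulis--Russo formula.

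Suppose that $x\leadsto u$. If $\Lambda_p\setminus\{c(u)\}$ reaches $x$, then the corresponding chain extends to $u$, so $\Lambda_p\cup\{c(x)\}$ reaches $u$. These two events have probabilities $S_p(x)-pI_{c(u)}(x)$ and $S_p(u)+(1-p)I_{c(x)}(u)$. Hence
\begin{equation}\label{eq:russo}
(1-p)I_{c(x)}(u)+pI_{c(u)}(x)\geq(S_p(x)-S_p(u))^+ .
\end{equation}

Consider the pairs $(u,a)$ such that $x\leadsto u$ for some $x$ with label $a$. For each of them, let $x_{u,a}$ be such a vertex with $S_p(x_{u,a})$ maximum. The pair $(x_{u,a},c(u))$ determines $(u,a)$, since $u$ is the only out-neighbour of $x_{u,a}$ with its colour. Summing~\eqref{eq:russo} over these pairs thus gives
\[
\sigma'(p)\geq\sum_{(u,a)}\big(S_p(x_{u,a})-S_p(u)\big)^+=\int_0^1\sum_{u\notin R_\theta}\kappa_{R_\theta}(u)\,d\theta,
\]
where $R_\theta=\{x\mid S_p(x)>\theta\}$. For $\frac{15}{16}\leq\theta<1$, the set $R_\theta$ consists of robust vertices and $B\subseteq R_\theta\subseteq U$. By Lemma~\ref{lem:boundary}, $\sigma'(p)\geq\frac1{32}(\omega|B|-4|U|)$. Integrating over $p$, we get
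\[
|U|\geq\sigma(1/2)\geq\frac1{64}(\omega|B|-4|U|).
\]
This says that $\omega|B|\leq68|U|$, contrary to the hypothesis.
\end{proof}

\section{Spreading the uncoloured vertices}\label{sec:spread}

The in-degrees of $D$ may be unbounded. We therefore measure the density of a hole set in an auxiliary graph, given by a standard property of minimum feedback arc sets.

\begin{lemma}\label{lem:order}
For every digraph $D'$ there is a graph $\Gamma$ on $V(D')$, of maximum degree at most $\Delta^+(D')$, whose independent sets are acyclic in $D'$.
\end{lemma}
\begin{proof}
Order the vertices so that the number of backward arcs is minimum, and let the edges of $\Gamma$ be these arcs. Every directed cycle contains a backward arc. A vertex $v$ is incident with at most $d^+(v)$ backward arcs, since otherwise moving it to the last position would improve the order.
\end{proof}

\begin{theorem}\label{thm:first}
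If $\Delta^+(D)\leq\Delta$ and $\bic(D)\leq\omega$, where $\omega\geq 1$, then
\[
\dic(D)\leq\frac{\Delta+1+\omega}{2}+1088\,\frac{\Delta+1}{\omega}+6\log_2(\Delta+1)+11 .
\]
\end{theorem}

The proof minimises a potential summed over trees. The way these trees grow is inspired by Haxell's argument for independent transversals~\cite{haxell}.

\begin{proof}
Let $\Gamma$ be the graph given by Lemma~\ref{lem:order} for $D$. We write $N[\cdot]$ for closed neighbourhoods in $\Gamma$. Set
\[
q=544\,\frac{\Delta+1}{\omega},\qquad M=(\Delta+1)^3,\qquad m=\lceil q+\log_2M\rceil+4 .
\]
It suffices to find a hole set $H$ such that $\Gamma[H]$ is $2m$-colourable. Indeed, then $\dic(D)\leq k+2m$, which is at most the stated bound.

Consider the pairs $(H,H_0)$ where $H$ is a hole set, $H_0\subseteq H$, and $\Gamma[H_0]$ is $2m$-colourable. Call such a pair \emph{extremal} if $|H_0|$ is maximum over all pairs. Suppose for a contradiction that some vertex $v$ lies in $H\setminus H_0$ for an extremal pair, and fix $v$.

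Define an auxiliary digraph on $V(D)$, with an arc from $z$ to $u\neq z$ whenever $u$ is an out-neighbour in $D$ of a vertex at distance at most $2$ from $z$ in $\Gamma$. Its out-degrees are at most $(1+\Delta^2)\Delta\leq M$. Let $\cZ$ be the family of vertex sets of its out-trees rooted at $v$. There are at most $4^{j-1}$ rooted plane trees with $j$ vertices, so $\cZ$ has at most $(4M)^{j-1}$ members of size $j$. As $2^{m-1-q}\geq8M$,
\begin{equation}\label{eq:trees}
\sum_{Z\in\cZ}2^{-(m-1-q)|Z|}\leq\sum_{j\geq1}(4M)^{j-1}(8M)^{-j}<1 .
\end{equation}

Given $H$, let
\[
\ell(Z)=|N[Z]\cap H|,\qquad\psi(Z)=2^{\ell(Z)-(m-1)|Z|},\qquad\Psi=\sum_{Z\in\cZ}\psi(Z).
\]
Among the extremal pairs with $v\in H\setminus H_0$, fix one that minimises $\Psi$. Call a vertex $u$ \emph{heavy} if $|N[u]\cap H|\geq2m$, and \emph{light} otherwise. The vertex $v$ is heavy, as it could otherwise be added to $H_0$. In particular,
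\begin{equation}\label{eq:big}
\Psi\geq\psi(\{v\})>1 .
\end{equation}

For $Z\in\cZ$, let
\[
C(Z)=N[Z]\cup\{x\mid |N[x]\cap N[Z]\cap H|\geq m\}.
\]
Every vertex of $C(Z)$ is at distance at most $2$ from $Z$ in $\Gamma$. By double counting,
\begin{equation}\label{eq:C}
|C(Z)|\leq(\Delta+1)\Big(|Z|+\frac{\ell(Z)}{m}\Big).
\end{equation}
Finally, for each vertex $x$, set
\[
\alpha(x)=\sum_{Z\in\cZ:\ x\in N[Z]}\psi(Z)\qquad\text{and}\qquad\beta(x)=\sum_{Z\in\cZ:\ x\in C(Z)}\psi(Z).
\]

\begin{claim}\label{cl:cost}
Let $h\in H$, and let $u\notin H$ be light. If $H'=(H\setminus\{h\})\cup\{u\}$ is a hole set, then $\alpha(h)\leq2\alpha(u)$.
\end{claim}
\begin{proofclaim}
As $u$ is light, $H_0'=(H_0\setminus\{h\})\cup\{u\}$ induces a $2m$-colourable subgraph of $\Gamma$. The maximality of $|H_0|$ forces $h\in H_0$. So $(H',H_0')$ is extremal and $v\in H'\setminus H_0'$. When $H$ is replaced by $H'$, the term $\psi(Z)$ is multiplied by at most $1+\mathbf 1_{u\in N[Z]}-\frac12\mathbf 1_{h\in N[Z]}$. The minimality of $\Psi$ gives $\alpha(u)-\frac12\alpha(h)\geq0$.
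\end{proofclaim}

A \emph{heavy path} is a directed path $x_0x_1\dots x_n$ of $D$, with $n\geq0$, in which $x_1,\dots,x_n$ are heavy.

\begin{claim}\label{cl:path}
Every heavy path $x_0x_1\dots x_n$ satisfies $\alpha(x_0)\leq2\beta(x_n)$.
\end{claim}
\begin{proofclaim}
Start with any $Z\in\cZ$ such that $x_0\in N[Z]$. While $x_n\notin C(Z)$, take the largest $i$ with $x_i\in C(Z)$ and add $x_{i+1}$ to $Z$. The new set is in $\cZ$ by the definition of the auxiliary digraph. Since $x_{i+1}$ is heavy and was not in $C(Z)$, the value of $\ell$ grows by at least $m$, so $\psi$ at least doubles.

The process ends, after $j\geq0$ steps say, with a set $Z'\in\cZ$ such that $x_n\in C(Z')$. The initial set has weight at most $2^{-j}\psi(Z')$. Each added vertex comes later on the path than all vertices of the path already in the set. So the initial set is determined by $Z'$ and $j$: it is obtained by deleting the last $j$ vertices of the path that lie in $Z'$. Therefore $\alpha(x_0)\leq\sum_{j\geq0}2^{-j}\beta(x_n)$.
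\end{proofclaim}

\begin{claim}\label{cl:mean}
$\sum_{Z\in\cZ}\psi(Z)\ell(Z)\leq q\sum_{Z\in\cZ}\psi(Z)|Z|$.
\end{claim}
\begin{proofclaim}
For $\tau>0$, let $B_\tau=\{h\in H\mid\alpha(h)>2\tau\}$, and let $U_\tau$ be the set of last vertices of heavy paths $x_0\dots x_n$ with $\alpha(x_0)>\tau$. Paths of length $0$ are allowed, so $B_\tau\subseteq U_\tau$. By Claim~\ref{cl:path}, every $x\in U_\tau$ has $\beta(x)>\tau/2$.

If $u\notin U_\tau$ has an in-neighbour in $U_\tau$, then $u$ is light and $\alpha(u)\leq\tau$. By Claim~\ref{cl:cost}, the conclusion of Lemma~\ref{lem:exchange} fails for $B_\tau$ and $U_\tau$. Hence $\omega|B_\tau|\leq68|U_\tau|$. Integrating over $\tau>0$ gives
\[
\frac\omega2\sum_{h\in H}\alpha(h)\leq136\sum_{x\in V(D)}\beta(x).
\]
The two sums equal $\sum_Z\psi(Z)\ell(Z)$ and $\sum_Z\psi(Z)|C(Z)|$. By~\eqref{eq:C} and the definition of $q$,
\[
\sum_Z\psi(Z)\ell(Z)\leq\frac q2\sum_Z\psi(Z)|Z|+\frac{q}{2m}\sum_Z\psi(Z)\ell(Z).
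\]
The claim follows because $q\leq m$.
\end{proofclaim}

Choose $Z\in\cZ$ at random with probability $\psi(Z)/\Psi$. By Claim~\ref{cl:mean}, $q|Z|-\ell(Z)$ has non-negative expectation. Jensen's inequality and~\eqref{eq:trees} yield
\[
1\leq\mathbb E\big[2^{q|Z|-\ell(Z)}\big]=\frac1\Psi\sum_{Z\in\cZ}2^{-(m-1-q)|Z|}<\frac1\Psi ,
\]
which contradicts~\eqref{eq:big}.
\end{proof}

\section{Proof of the main theorem and its corollaries}\label{sec:final}

To replace $\log_2(\Delta+1)$ by $\log_2(\Delta+2-\omega)$, we delete acyclic sets that meet all maximum bicliques. This is the method of Rabern~\cite{rabern} and King~\cite{king}, used in~\cite{kp} when both in- and out-degrees are bounded. Lemma~\ref{lem:order} adapts it to our setting. We need two known results.

\begin{lemma}[Kostochka~\cite{kostochka}, see also~\cite{king}]\label{lem:kostochka}
Let $G$ be a graph with $\omega(G)>\frac23(\Delta(G)+1)$. In each connected component of the intersection graph of the maximum cliques of $G$, the cliques have at least $2\omega(G)-\Delta(G)-1$ vertices in common.
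\end{lemma}

\begin{theorem}[Haxell~\cite{haxell}]\label{thm:haxell}
If the vertices of a graph of maximum degree at most $b$, where $b\geq1$, are partitioned into sets of size at least $2b$, then some independent set has exactly one vertex in each part.
\end{theorem}

\begin{lemma}\label{lem:hit}
Let $\Delta^+(D)\leq\Delta$ and $\bic(D)\leq\omega$. Suppose that $b=\Delta+1-\omega\geq1$ and $\omega>3b$. Then $D$ has an acyclic set $I$ with $\Delta^+(D-I)\leq\Delta-1$ and $\bic(D-I)\leq\omega-1$.
\end{lemma}
\begin{proof}
Every vertex outside a maximal acyclic set has an out-neighbour in it. So it suffices to find an acyclic set meeting all bicliques of size $\omega$, and to extend it to a maximal one. We may assume that $\bic(D)=\omega$.

Apply Lemma~\ref{lem:kostochka} to the graph whose edges are the digons of $D$. The common intersections of the components are disjoint sets $F_1,\dots,F_t$, each of size at least $\omega-b\geq2b$, and every biclique of size $\omega$ contains one of them. A vertex of $F_i$ lies in a biclique of size $\omega$ that is disjoint from the other sets $F_j$. It thus has at most $\Delta-(\omega-1)=b$ out-neighbours in those sets.

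Let $D'$ be the digraph on $\bigcup_iF_i$ formed by the arcs of $D$ between distinct sets $F_i$. Lemma~\ref{lem:order} and Theorem~\ref{thm:haxell} give a set with exactly one vertex in each $F_i$ that is acyclic in $D'$. This set is also acyclic in $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that (b) holds, and let $b=\Delta+1-\omega$. If $b=0$, the result follows from $\dic(D)\leq\Delta+1$. For fixed $b\geq1$, we prove by induction on $\omega$ that
\begin{equation}\label{eq:ind}
\dic(D)\leq\frac{\Delta+1+\omega}{2}+1088\max\Big\{\frac43,\frac{\Delta+1}{\omega}\Big\}+6\log_2b+23 .
\end{equation}
If $\omega\leq3b$, then $\Delta+1\leq4b$, and~\eqref{eq:ind} follows from Theorem~\ref{thm:first}. If $\omega>3b$, we use one colour on the set $I$ of Lemma~\ref{lem:hit} and apply induction to $D-I$ with parameters $\Delta-1$ and $\omega-1$. This leaves $b$ unchanged and lowers the first term by $1$, and the maximum equals $\frac43$ for both pairs of parameters. So~\eqref{eq:ind} holds. It implies the stated bound, because $(\Delta+1)/\omega\geq1$ and $1088\cdot\frac43+23<1500$.

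Assume now that (a) holds. We use the reduction introduced in~\cite{pa} and developed in~\cite{kp}. Partition $V(D)$ into a set $X$ of vertices of out-degree at most $\Delta$ and a set $Y$ of vertices of in-degree at most $\Delta$. Form $\tilde D$ as follows: keep the arcs inside $X$, reverse the arcs inside $Y$, delete the arcs from $Y$ to $X$, and then turn each arc from $X$ to $Y$ into a digon.

The out-degree in $\tilde D$ is $d_D^+(x)$ for $x\in X$ and $d_D^-(y)$ for $y\in Y$, so $\Delta^+(\tilde D)\leq\Delta$. If $K$ is a biclique of $\tilde D$, then $K\cap X$ and $K\cap Y$ are bicliques of $D$, and $D$ has all arcs from the first to the second. So $\bic(\tilde D)\leq\jn(D)\leq\omega$. Finally, a directed cycle of $D$ lies in $X$, lies in $Y$, or uses an arc from $X$ to $Y$. In each case its vertex set contains a directed cycle of $\tilde D$. Hence $\dic(D)\leq\dic(\tilde D)$, and we apply case (b) to $\tilde D$.
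\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sqrt}]
Let $b=\Delta+1-\omega$. Since $\dic(D)\leq\Delta+1$, we may assume that $b\geq1$. Apply Theorem~\ref{thm:main} with $\omega'=\omega+\lceil\sqrt b\rceil\leq\Delta+1$. We have
\[
\frac{\omega'-\omega}{2}\leq\sqrt b,\qquad
\log_2(\Delta+2-\omega')\leq2\sqrt b,\qquad
\frac{\Delta+1}{\omega'}\leq1+\frac{b-\sqrt b}{\sqrt b}=\sqrt b ,
\]
and the first bound follows. For the second, take $\varepsilon=10^{-8}$. If $b<10^8$, then $\lceil\Delta+1-\varepsilon b\rceil=\Delta+1$. Otherwise $1600\sqrt b\leq b/4$, so $\dic(D)\leq\Delta+1-b/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:join}]
Let $\omega=\min\{\jn(D),\Delta+1\}$ and $b=\Delta+1-\omega$. Corollary~\ref{cor:sqrt} gives $b\leq2j+3200\sqrt b$. Hence $b=O(j+1)$, and then $b\leq2j+O(\sqrt{j+1})$. If $j\leq(\frac12-\delta)\Delta$, it follows that $\omega\geq\max\{1,\,2\delta\Delta-O(\sqrt{\Delta+1})\}$, so $(\Delta+1)/\omega=O_\delta(1)$. Theorem~\ref{thm:main} now gives
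\[
b\leq2j+12\log_2(b+1)+O_\delta(1)\leq2j+12\log_2(j+1)+O_\delta(1).\qedhere
\]
\end{proof}

\section{Further research}

We have not been able to remove the error term from Theorem~\ref{thm:main}. The exact statement, which is in the spirit of the conjectures of~\cite{kp}, would imply Conjecture~\ref{conj:reed}.

\begin{question}
Does every digraph $D$ satisfy $\dic(D)\leq\lceil\frac12(\dmin(D)+1+\jn(D))\rceil$?
\end{question}

Section~\ref{sec:move} uses at most one colour more than this bound, so almost all of the loss comes from colouring the hole set. The term $(\Delta+1)/\omega$ appears because Lemma~\ref{lem:exchange} only dilutes the uncoloured vertices to a density of order $1/\omega$. The logarithm comes from counting the trees in~\eqref{eq:trees}. Removing both would answer the following weaker question.

\begin{question}
Is there a constant $C$ such that every digraph $D$ satisfies $\dic(D)\leq\frac12(\dmin(D)+\jn(D))+C$?
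\end{question}

\end{document}
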